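\documentclass{amsart}
\usepackage{amssymb}
\usepackage[T1]{fontenc}
\usepackage[pdfborder={0 0 0}]{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{fact}[thm]{Fact}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand\no{\mathbf{No}}
\newcommand\on{\mathbf{On}}
\newcommand\PP{\mathbf{P}}
\newcommand\R{\mathbb{R}}
\newcommand\N{\mathbb{N}}
\newcommand\Z{\mathbb{Z}}
\newcommand\LL{\mathbb{L}}
\newcommand\B{\mathfrak{B}}
\newcommand\W{\mathfrak{W}}
\newcommand\Q{\mathfrak{Q}}
\newcommand\G{\mathfrak{G}}
\newcommand\fa{\mathfrak{a}}
\newcommand\fb{\mathfrak{b}}
\newcommand\fc{\mathfrak{c}}
\newcommand\fd{\mathfrak{d}}
\newcommand\fe{\mathfrak{e}}
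\newcommand\fl{\mathfrak{l}}
\newcommand\m{\mathfrak{m}}
\newcommand\n{\mathfrak{n}}
\newcommand\p{\mathfrak{p}}
\newcommand\q{\mathfrak{q}}
\newcommand\fs{\mathfrak{s}}
\newcommand\w{\mathfrak{w}}
\newcommand\z{\mathfrak{z}}
\newcommand\eps{\varepsilon}
\newcommand\ph{\varphi}
\newcommand\sle{\leq_{s}}
\DeclareMathOperator\supp{S}
\DeclareMathOperator\lab{lab}

\title{Surreal numbers, composition and the chain rule}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct a composition law on the whole of Conway's field of surreal numbers, together with a surreal derivation that obeys the chain rule. Both are compatible with infinite sums, with exponentiation and with all hyperlogarithms. Each surreal number becomes a monotone, locally analytic function of a positive infinite argument, and the positive infinite numbers form an ordered group under composition. This answers a question of Berarducci and Mantova and provides the two operations called for by van der Hoeven's conjecture on surreal numbers and hyperseries.
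\end{abstract}

\maketitle

\section{Introduction}

The field $\no$ of surreal numbers \cite{Con} is a field of generalized power series and carries an exponential function \cite{Gon}. Berarducci and Mantova \cite{BM18} proved that it admits a \textbf{surreal derivation}. This is a derivation $\partial$ with kernel $\R$ which commutes with infinite sums, satisfies $\partial\exp(f)=\exp(f)\partial f$, and is positive on $\no^{>\R}$. Their derivation $\partial_{\mathrm{BM}}$ is surjective. Aschenbrenner, van den Dries and van der Hoeven \cite{ADH19} showed that it makes $\no$ an elementary extension of the differential field of transseries.

A conjecture of van der Hoeven \cite{vdH,ADH18} asks for more: a surreal number should be a function of $\omega$, which can be evaluated at any positive infinite number, and $\partial$ should be the derivative of that function. In \cite{BM19} Berarducci and Mantova defined such a composition on the subfield of omega-series. They also proved that $\partial_{\mathrm{BM}}$ is compatible with \emph{no} composition on $\no$, and asked whether $\no$ has a composition with a compatible surreal derivation at all.

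Since then, Bagayoko and van der Hoeven have equipped $\no$ with hyperlogarithms $L_\alpha$, the transfinite iterates of $\log$ \cite{BHa}, building on \cite{DHK,BHK}. They have also represented every number as a hyperseries in $\omega$ \cite{BHb}. Bagayoko defined a derivation and a composition on finitely nested hyperseries \cite{Bag22}. For numbers with infinitely nested expansions, he defined $f\circ g$ when $f$ involves only ordinals below some bound $\lambda$ and all $L_\gamma g$ with $\gamma<\lambda$ are monomials \cite[Thm.~2]{Bag24}. On omega-series, compositional inverses were obtained in \cite{Bag25} and monotonicity in \cite{Man}. To our knowledge, neither a composition on all of $\no$ nor a derivation on $\no$ compatible with the hyperlogarithms has been constructed before. We prove:

\begin{thmA}[\ref{thm:comp}]
There is a map $\circ:\no\times\no^{>\R}\to\no$ such that:
\begin{enumerate}
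\item for each $g>\R$, the map $f\mapsto f\circ g$ is an $\R$-linear automorphism of the ordered field $\no$ which commutes with infinite sums, $\exp$ and all $L_\alpha$;
\item $(f\circ g_1)\circ g_2=f\circ(g_1\circ g_2)$, $f\circ\omega=f$ and $\omega\circ g=g$;
\item for each $f>\R$, the map $g\mapsto f\circ g$ is strictly increasing.
\end{enumerate}
In particular, $(\no^{>\R},\circ,<)$ is an ordered group.
\end{thmA}

\begin{thmB}[\ref{thm:der}]
There is a surreal derivation $\partial$ with $\partial\omega=1$ such that, for all $f\in\no$ and $g>\R$:
\begin{enumerate}
\item $\partial(f\circ g)=(\partial f\circ g)\,\partial g$, and $\partial L_\alpha g=\partial g/\prod_{\beta<\alpha}L_\beta g$ for all $\alpha$;
\item $f\circ(g+\delta)=\sum_{k}(\partial^kf\circ g)\,\delta^k/k!$ for all sufficiently small $\delta$;
\item the function $g\mapsto f\circ g$ is strictly increasing, constant or strictly decreasing according as $\partial f$ is positive, zero or negative.
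\end{enumerate}
\end{thmB}

The new derivation has the same first order properties as $\partial_{\mathrm{BM}}$.

\begin{thmC}[\ref{thm:closed}]
$(\no,\partial)$ is a Liouville closed $H$-field with small derivation, and it is elementarily equivalent to the ordered differential field of transseries.
\end{thmC}

Theorem A also shows that the automorphisms of $\no$ preserving $\exp$ and infinite sums act transitively on $\no^{>\R}$. Whether there is any non-trivial such automorphism was asked in \cite{BM19}; see also \cite{KKS}. Our construction uses global choice, and we do not claim that $\circ$ is unique. Nor do we determine the exact radius of validity in Theorem B(2).

\medskip

To define $f\mapsto f\circ g$, we exhaust $\no$ by a tower of subfields and extend the substitution $\omega\mapsto g$ one step at a time. A step adjoins either a hyperexponential or a \emph{nest}, namely the sequence of monomials underlying an expression such as
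\[
\sqrt{\omega}+e^{\sqrt{\log\omega}+e^{\sqrt{\log\log\omega}+\cdots}}.
\]
Such an expression describes a proper class of numbers, so nests must be labelled, and substitutions must preserve the labels. This general plan, with nested indices as labels, is that of \cite{BHb,Bag24}. Section \ref{sec:nests} proves the versions of the structure theorems of those papers that we need, directly from the definition of $L_\alpha$.

There are then three difficulties. The first is summability. We solve it with a single condition on supports, which survives every step of the tower (Proposition \ref{prop:sum}).

The second is caused by nests satisfying $L_\alpha\m_i=\ph-1/\m_{i+1}$ with the same $\alpha$ and $\ph$ for all $i$. These exist, for instance, for $\alpha=\omega^\omega$ and $\ph=\omega$. A substitution can send two nests with the same $\ph$ to nests with different $\ph$, so the labels have to be chosen coherently along the tree of truncations (Proposition \ref{prop:labels}).

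The third is that the image of a nest solves an infinite system of equations with many solutions. We single out one of them by a summability condition which is stable under composition. One estimate (Proposition \ref{prop:lip}) then yields both the uniqueness of our substitutions, hence associativity, and monotonicity. The derivation is defined last, by differentiating $g\mapsto f\circ g$ at $\omega$.

\setcounter{tocdepth}{1}
\tableofcontents

\section{Surreal numbers and hyperlogarithms}

\subsection{Series and simplicity}

We work in NBG with global choice and use the basic notions of \cite{BM18}: monomials, the support $\supp(x)$, truncations, summable families, strongly linear maps, the relations $\prec,\preceq,\asymp,\sim$, and the simplicity relation $\sle$. We write $\fd(x)$ for the leading monomial of $x$, and $\PP:=\no^{>\R}$. For $x,y>0$, we write $x\ll y$ if $\log x\prec\log y$. The \textbf{cut} of $y$ over a subfield $K\not\ni y$ is the class of numbers that compare with all elements of $K$ as $y$ does.

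A class of monomials is \textbf{well-based} if it contains no strictly increasing sequence. By Neumann's lemma \cite{Neu}, a well-based set of infinitesimal monomials generates a well-based semigroup, in which each element has finitely many factorizations. By Higman's lemma \cite{Hig}, the finite words over a well-quasi-order are well-quasi-ordered by embedding.

An ordered class is \textbf{saturated} if for any two subsets $A<B$, possibly empty, some element lies strictly between them. Back-and-forth along a global well-order gives an isomorphism between any two saturated classes, uniformly in parameters. The class $\no$ is saturated.

\begin{fact}[{\cite[\S\S2, 4]{BM18}}]\label{fact:simple}
Let $\m,\n$ be monomials and let $u$ be purely infinite.
\begin{enumerate}
\item $\m$ is the simplest positive number in its archimedean class. Negation preserves $\sle$, and $\m\sle\n$ implies $\m^{-1}\sle\n^{-1}$.
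\item If $x\sle y$ and $x,y\prec\supp(z)$, then $z+x\sle z+y$.
\item If $\m\sle\n$ and $\log\m,\log\n\prec\supp(u)$, then $e^u\m\sle e^u\n$.
\item If $u>0$, $1\prec\m\sle\fd(u)$ and $\log\m\prec u$, then $e^{\m}\sle e^u$.
\end{enumerate}
\end{fact}

\subsection{Hyperlogarithms}

The field $\LL$ of logarithmic hyperseries \cite{DHK} consists of the Hahn series in the monomials $\prod_{\gamma<\rho}\ell_\gamma^{r_\gamma}$, where $\rho\in\on$ and $r_\gamma\in\R$. It has a logarithm with $\log\prod\ell_\gamma^{r_\gamma}=\sum r_\gamma\ell_{\gamma+1}$, a derivation with $\ell_\gamma'=1/\prod_{\beta<\gamma}\ell_\beta$, and a composition obeying the chain rule. For $\gamma\leq\alpha$ there is a unique $\ell_\alpha^{\uparrow\gamma}\in\LL$ with $\ell_\alpha^{\uparrow\gamma}\circ\ell_\gamma=\ell_\alpha$. Sums and products of ordinal indices are the usual non-commutative ones.

\begin{fact}[\cite{BHa}]\label{fact:hyp}
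There is a map $\LL\times\PP\to\no$, $(f,s)\mapsto f(s)$, such that:
\begin{enumerate}
\item $f\mapsto f(s)$ is a strongly linear embedding of ordered fields, $\ell_0(s)=s$, $\ell_1(s)=\log s$, and $(f\circ f_1)(s)=f(f_1(s))$ for $f_1\in\LL^{>\R}$;
\item $f(s+\delta)=\sum_kf^{(k)}(s)\delta^k/k!$ whenever $\delta\prec s$;
\item $L_\gamma s:=\ell_\gamma(s)$ defines an increasing bijection of $\PP$, with inverse $E_\gamma$;
\item $L_{\lambda_1+\dots+\lambda_k}=L_{\lambda_k}\cdots L_{\lambda_1}$ for powers $\lambda_1\geq\dots\geq\lambda_k$ of $\omega$, and $L_{\lambda\omega}L_\lambda s=L_{\lambda\omega}s-1$ for every power $\lambda$ of $\omega$.
\end{enumerate}
\end{fact}

\begin{defn}
Let $\alpha\geq1$ and $s,t\in\PP$. We write $s\equiv_\alpha t$ if $L_\gamma s\asymp L_\gamma t$ for some $\gamma<\alpha$. We call $s$ \textbf{$\alpha$-atomic} if $L_\gamma s$ is a monomial for all $\gamma<\alpha$. A number $\delta$ is \textbf{$\alpha$-negligible at $s$} if $\alpha$ is a successor and $\delta\preceq1$, or $\alpha$ is a limit and $\delta\prec1/L_\gamma s$ for some $\gamma<\alpha$.
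\end{defn}

The relation $\equiv_\alpha$ is an equivalence with convex classes. Negligibility at $s$ depends only on the class of $s$.

\begin{fact}[\cite{BHa}]\label{fact:atomic}
Let $\lambda>1$ be a power of $\omega$.
\begin{enumerate}
\item Each $\equiv_\lambda$-class contains exactly one $\lambda$-atomic number $\fa$, which is its simplest element. No term of $L_\lambda\fa$ is $\lambda$-negligible at $\fa$.
\item If $\fa'<\fa<\fa''$ range over the $\lambda$-atomic numbers simpler than $\fa$, and $\gamma$ ranges over the ordinals below $\lambda$, then
\[
L_\lambda\fa=\{\R,\ L_\lambda\fa'+1/L_\gamma\fa'\}\mid\{L_\lambda\fa''-1/L_\gamma\fa,\ L_\gamma\fa\}.
\]
\item $\omega$ is the only number which is $\alpha$-atomic for all $\alpha$.
\end{enumerate}
\end{fact}

\begin{lem}\label{lem:basic}
Let $\alpha\geq1$ and $s,t\in\PP$.
\begin{enumerate}
\item $s\equiv_\alpha t$ if and only if $L_\alpha t-L_\alpha s$ is $\alpha$-negligible at $s$.
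\item For each $\beta$ there is $n\in\N$ such that $L_\alpha L_\beta s-L_{\beta+\alpha}s+n$ is $(\beta+\alpha)$-negligible at $s$. In particular $L_\alpha L_\beta s\sim L_{\beta+\alpha}s$. If $\alpha=\omega^\eta$ with $\eta$ a limit, then $n=0$.
\item $L_\rho s-L_\rho\omega\prec1$ for all large $\rho$.
\item If $\gamma<\alpha$ and $G=L_\alpha E_\gamma$, then $1/s-1/t\preceq1/Gs-1/Gt$ and $Gs-Gt\preceq s-t$.
\end{enumerate}
\end{lem}
\begin{proof}
The function $G=L_\alpha E_\gamma$ is given by $\ell_\alpha^{\uparrow\gamma}$. Its derivative $1/\prod_{\gamma\leq\beta<\alpha}L_\beta E_\gamma s$ lies between $1/(s\log^2s)$ and $1/s$, and
\begin{equation}\label{eq:first}
G(s+\delta)-G(s)\sim G'(s)\delta\qquad(0\neq\delta\prec s).
\end{equation}

(1) This is clear for successors, so let $\alpha$ be a limit. If $s\equiv_\alpha t$, then $L_\gamma t-L_\gamma s\prec1$ for some $\gamma<\alpha$, and \eqref{eq:first} gives $L_\alpha t-L_\alpha s\prec1/L_\gamma s$. Conversely, the last inequality, \eqref{eq:first} and monotonicity give $|L_{\gamma+1}t-L_{\gamma+1}s|<1$.

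(2) We use induction on $\alpha$. It gives $L_\gamma L_\beta s\sim L_{\beta+\gamma}s$ for $\gamma<\alpha$, so the notions of negligibility that occur agree. If $\alpha$ is a power of $\omega$, Fact \ref{fact:hyp}(4) reduces us to $\beta<\alpha$. Let $\mu<\alpha$ be a power of $\omega$. If $\mu\omega=\alpha$, applying $L_\mu$ lowers $L_\alpha$ by $1$. Otherwise it preserves the $\equiv_\alpha$-class, because it lowers $L_{\mu\omega}$ by $1$. We conclude by (1). If $\alpha=\lambda+\alpha'$, with $\lambda$ the largest power of $\omega$ below $\alpha$, apply $L_{\alpha'}$ to $L_\lambda L_\beta s\asymp L_{\beta+\lambda}s$ and use (1).

(3) The simplest element of the $\equiv_\lambda$-class of $s$ can only become simpler as $\lambda$ grows. It is therefore eventually constant, hence equal to $\omega$.

(4) If $s\sim t$, use \eqref{eq:first} and $Gs\preceq\log s$. Otherwise, say $s<t$. Then $Gt\prec t\asymp t-s$, and replacing $t$ by the smaller number $s+s/\log s$ shows that $1/Gs-1/Gt\succeq(\log s)^{-5}\succ1/s$.
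\end{proof}

The next expansion is the one used to define hyperexponentials in \cite{BHK}.

\begin{lem}\label{lem:taylor}
Let $\fa$ be $\alpha$-atomic and $\gamma<\alpha$. Let $\Q$ be the well-based set of the monomials $\prod_{\beta<\beta'<\alpha}L_{\beta'}\fa$ with $\gamma\leq\beta<\alpha$, and let $\q=\max\Q$. For $\kappa=\pm1$ there are numbers $c_k$ with $\supp(c_k)\subseteq\q\Q^{k-1}$ such that, whenever $\q\delta\prec1$,
\[
\bigl(L_\gamma E_\alpha(L_\alpha\fa+\delta)\bigr)^\kappa=(L_\gamma\fa)^\kappa\Bigl(1+\kappa\q\delta+\sum_{k\geq2}c_k\delta^k\Bigr).
\]
\end{lem}
\begin{proof}
Let $\vartheta f:=f'\prod_{\beta<\alpha}\ell_\beta$. The formal inverse of the Taylor series of $\ell_\alpha^{\uparrow\gamma}$ at $L_\gamma\fa$ has coefficients $(\vartheta^k\ell_\gamma)(\fa)/k!$. The elements of $\Q$ are the values at $\fa$ of the series $\vartheta\ell_\beta/\ell_\beta$, so the supports are as stated. Neumann's lemma justifies substituting $\delta$. The case $\kappa=-1$ follows by inverting the series.
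\end{proof}

Note that $1\preceq\Q\preceq(L_{\gamma+1}\fa)^2$. If $\alpha$ is a limit, each element of $\Q$ dominates some $L_\beta\fa$ with $\beta<\alpha$.

\section{Nests}\label{sec:nests}

\subsection{Schemes}

\begin{defn}\label{def:scheme}
A \textbf{scheme} is a sequence $\Sigma=(\alpha_i,\ph_i,\eps_i,h_i)_{i\geq i_0}$, where $\alpha_i\geq1$ is an ordinal, $\ph_i\in\PP$, $\eps_i=\pm1$, and $h_i$ is one of the functions $y$, $1/y$, $\log y$. We require that $h_i=\log$ exactly when $\alpha_i$ is a successor, and that $\alpha_{i+1}\geq2$ in that case.

A sequence $y=(y_i)$ in $\PP$ is a \textbf{follower} of $\Sigma$ if, with $x_{i+1}:=h_i(y_{i+1})$:
\begin{enumerate}
\item $L_{\alpha_i}y_i-\ph_i\sim\eps_ix_{i+1}$;
\item $x_{i+1}\prec\supp(\ph_i)$;
\item $x_{i+1}$ is not $\alpha_i$-negligible at $y_i$.
\end{enumerate}
It is \textbf{exact} if equality holds in (1). A \textbf{nest} is an exact follower, given with its scheme, in which each $y_i$ is $\alpha_i$-atomic.
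\end{defn}

We freely discard finitely many initial terms, and we identify nests or schemes that agree for large $i$. A \textbf{shift} is a translation of the indices. By Lemma \ref{lem:basic}(1), and given (1), condition (3) says that $y_i\not\equiv_{\alpha_i}E_{\alpha_i}\ph_i$. Equivalently, $x_{i+1}$ is not negligible at $E_{\alpha_i}\ph_i$.

Let $\gamma_i:=1$ if $h_{i-1}=\log$ and $\gamma_i:=0$ otherwise, and put $z_i:=L_{\gamma_i}y_i$. Then $\gamma_i<\alpha_i$ and $x_i=z_i^{\pm1}$. We write $x_i(y)$ and $z_i(y)$ when needed. By (2) if $x_{i+1}\succ1$, and by (2) and (3) otherwise,
\begin{equation}\label{eq:decay}
y_{i+1}\prec L_\beta y_i\ \ (\beta<\alpha_i),\qquad z_{i+1}\prec\log z_i,\qquad\fb^{\pm1}\preceq\log z_i\ \ (\fb\in\supp(\ph_i)).
\end{equation}

Two followers $y,y'$ of $\Sigma$ are \textbf{equivalent} if $x_i\sim x_i'$ for large $i$. This holds as soon as $y_i\equiv_{\alpha_i}y_i'$ for one $i$. In a nest all $x_i$ are monomials, so equivalent nests are equal.

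We let $F_\Sigma$ be the smallest field that contains $\R$, all $\ph_i$ and their supports, and is closed under $L_\beta$ and $E_\beta$ for all $\beta\leq\alpha_i$ and all $i$. It is a set. For an exact follower, conditions (2) and (3) are inequalities between $x_{i+1}$ and elements of $F_\Sigma$.

\subsection{Expanding a cut}\label{sub:expansion}

Call a subfield $K$ of $\no$ \textbf{full} if it consists of all numbers supported on some group of monomials, contains $\omega$, and is closed under all $L_\gamma$ and $E_\gamma$. Call $y\in\PP$ \textbf{new} if $y\not\asymp t$ for all $t\in K$.

Let $y$ be new, and let $\alpha=\alpha(y)$ be least such that $L_\alpha y$ is not new. It exists by Lemma \ref{lem:basic}(3). Splitting $L_\alpha y\notin K$ at its first monomial outside $K$, we get
\[
L_\alpha y=\ph+\eps x,\qquad\ph\in K\cap\PP,\quad\eps=\pm1,\quad0<x\prec\supp(\ph).
\]
Here $x$ is not $\alpha$-negligible at $y$, since $y\equiv_\alpha E_\alpha\ph$ would contradict the minimality of $\alpha$. Put $y^\flat:=e^x$ if $\alpha$ is a successor, and $y^\flat:=x^{\pm1}\in\PP$ otherwise. Then $y^\flat$ is new, and $\alpha(y^\flat)\geq2$ in the first case.

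Iterating, we obtain a scheme with an exact follower $y,y^\flat,y^{\flat\flat},\dots$, the \textbf{expansion} of $y$ over $K$. The scheme depends only on the cut of $y$ over $K$, and $\flat$ maps this cut monotonically onto the cut of $y^\flat$. Let $D(y)$ be the class of the numbers in the cut of $y$ whose expansion is equivalent to that of $y$. It is a convex union of $\equiv_{\alpha(y)}$-classes, and $\flat$ maps it onto $D(y^\flat)$.

\begin{prop}\label{prop:simplest}
If $y$ is the simplest element of $D(y)$, its expansion is a nest.
\end{prop}
\begin{proof}
It suffices to show that $y$ is $\alpha$-atomic and that $y^\flat$ is the simplest element of $D(y^\flat)$. Write $\alpha=\lambda_1+\dots+\lambda_k$ with non-increasing powers of $\omega$. Let $s_j$ and $D_j$ be the images of $y$ and $D(y)$ under $L_{\lambda_1+\dots+\lambda_j}$. Suppose inductively that $\fa:=s_{j-1}$ is the simplest element of $D_{j-1}$, and put $\lambda:=\lambda_j$. Since $D_{j-1}$ is a union of $\equiv_\lambda$-classes, $\fa$ is $\lambda$-atomic. For the same reason, the classes of the numbers $\fa',\fa''$ of Fact \ref{fact:atomic}(2) do not meet $D_{j-1}$. Hence, for $\lambda>1$ and $v\in D_j$,
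\begin{equation}\label{eq:crit}
\text{if }v<L_\gamma\fa\text{ and }v+1/L_\gamma\fa\in D_j\text{ for all }\gamma<\lambda,\text{ then }s_j\sle v.
\end{equation}

Suppose $j<k$. Then $D_j$ is closed under multiplication by positive reals. For $\gamma<\lambda$, Lemma \ref{lem:basic}(2) gives $\alpha(L_\gamma\fa)=\lambda_j+\dots+\lambda_k>\alpha(s_j)$. So $s_j$ and $L_\gamma\fa$ lie in different cuts, and $D_j<L_\gamma D_{j-1}$. If $\lambda>1$, then $s_j$ is simplest in $D_j$ by \eqref{eq:crit}. If $\lambda=1$, let $\fb$ be the simplest element of $D_j$. It is a monomial with $\fb\sle\fd(s_j)$, and $\log\fb\prec s_j$ because $\fb<\fa^{1/n}\in D_{j-1}$ for all $n$. Thus $e^{\fb}\sle\fa$ by Fact \ref{fact:simple}(4), whence $\fb=s_j$.

We therefore reach $j=k$, and $y$ is $\alpha$-atomic. Let $\fb$ be the simplest element of $D(y^\flat)$, which is a monomial. We must show $\fb=y^\flat$. If $\lambda=1$, then $\fa=e^\ph(y^\flat)^\eps$, so $y^\flat$ is a monomial. Fact \ref{fact:simple}(1,3) gives $e^\ph\fb^\eps\sle\fa$, and equality follows.

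Let $\lambda>1$, write $s_k=\ph+\eps(y^\flat)^\kappa$ with $\kappa=\pm1$, and put $v:=\ph+\eps\fb^\kappa\in D_k$. Then $v\sle s_k$ by Fact \ref{fact:simple}(1,2). Since $v\sim s_k\prec L_\gamma\fa$, the converse follows from \eqref{eq:crit} once we know that $1/L_\gamma\fa\prec\fb^\kappa$ for all $\gamma<\lambda$. This is trivial for $\kappa=1$.

For $\kappa=-1$ we have $y^\flat<L_\gamma\fa$, so by convexity it suffices to show that $L_\gamma\fa\notin D(y^\flat)$ for all $\gamma<\lambda$. By Lemma \ref{lem:basic}(2), $\alpha(L_\gamma\fa)=\lambda$ and $(L_\gamma\fa)^\flat\sim y^\flat$. If $L_\gamma\fa\in D(y^\flat)$, it follows that $y^\flat\in D(y^{\flat\flat})$. Then the expansion $(y_i)$ satisfies $\alpha_i=\lambda$ and $y_i\equiv_\lambda y_{i+1}$ for large $i$. This contradicts \eqref{eq:decay}.
\end{proof}

\subsection{Towers}

For a class $\B$ of infinite monomials, let $\R((\B))$ be the space of numbers supported on $\B$. Let $T_\B$ be the field of numbers supported on $\exp\R((\B))$. A \textbf{chain} is a pair $(\alpha,\fa)$ with $\fa$ $\alpha$-atomic. Its \textbf{members} are the monomials $L_\beta\fa$ with $\beta<\alpha$.

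\begin{defn}
A \textbf{simple step} adds to $\B$ the members of a chain $(\alpha,\fa)$, where either $\alpha=1$ and $\log\fa\in\R((\B))$, or $\alpha>1$ is a power of $\omega$ and $L_\alpha\fa\in T_\B$. We let $K_\B$ be the union of the fields $T_{\B'}$, for $\B'$ obtained from $\B$ by set many simple steps.

A \textbf{nested step} adds the members of all the chains $(\alpha_i,\m_i)$ of a nest $\m$ with scheme $\Sigma$. It is allowed if $F_\Sigma\subseteq T_\B$, if $\supp(\ph_i)\subseteq\B$ whenever $\alpha_i$ is a successor, and if none of these members lies in $K_\B$.

A \textbf{tower} is a sequence $(\B_\nu)$ which starts with $\B_0=\{L_\gamma\omega:\gamma\in\on\}$, proceeds by simple or nested steps, and takes unions at limits. We write $T_\nu:=T_{\B_\nu}$.
\end{defn}

At each stage $\B$ we have $\log\B\subseteq\R((\B))$. So $T_\B$ contains $\B$ and is closed under $\log$, and $e^u\in T_\B$ whenever the infinite monomials of $u\in T_\B$ lie in $\B$. A \textbf{substitution} on $T_\B$ is a strongly linear embedding of ordered fields $T_\B\to\no$ that commutes with $s\mapsto f(s)$ for every $f\in\LL$. This makes sense by the next lemma.

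\begin{lem}\label{lem:closed}
Let $\B$ be a stage of a tower. Then $f(s)\in T_\B$ for all $f\in\LL$ and $s\in T_\B\cap\PP$, and $K_\B$ is full.

Moreover, let $\sigma:T_\B\to\no$ be a strongly linear embedding of ordered fields commuting with $\log$. Suppose that $\sigma L_\gamma\omega=L_\gamma\sigma\omega$ for all $\gamma$, and that $\sigma L_\beta\fa=L_\beta\sigma\fa$ for every added chain $(\alpha,\fa)$ and all $\beta\leq\alpha$. Then $\sigma$ is a substitution.
\end{lem}
\begin{proof}
Let $\sigma$ be as in the statement, possibly the identity. Call $s\in T_\B\cap\PP$ good if $L_\gamma s\in T_\B$ and $\sigma L_\gamma s=L_\gamma\sigma s$ for all $\gamma$. A monomial of $\LL$ takes the value $\exp\sum r_\gamma\log L_\gamma s$ at $s$. So for good $s$ we have $f(s)\in T_\B$ and $\sigma f(s)=f(\sigma s)$ for all $f\in\LL$. By Fact \ref{fact:hyp}(1,2), the numbers $f(s)$ with $f>\R$, and $s+\delta$ with $s\succ\delta\in T_\B$, are then good as well.

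The elements of $\B_0$ are good. For an added chain, $L_\alpha\fa$ is asymptotic to an element of an earlier stage, so it is good by induction. Using $L_\gamma\fa=\ell_\gamma^{\uparrow\alpha}(L_\alpha\fa)$ for $\gamma\geq\alpha$, we see that $\fa$ and all members of the chain are good. Finally, for any $s\in T_\B\cap\PP$ we have $\log s\sim r\fb$ with $r\in\R$ and $\fb\in\B$. So $\log s$ is good, and hence so is $s$.

Sequences of simple steps can be concatenated, so every subset of $K_\B$ lies in a single $T_{\B'}$. It remains to show, by induction on $\alpha$, that $E_\alpha s\in K_\B$ for $s\in K_\B\cap\PP$. We may assume that $\alpha$ is a power of $\omega$. If $\alpha=1$, add the infinite monomials of $s$. Otherwise let $\fa\equiv_\alpha E_\alpha s$ be atomic. Then $L_\alpha\fa$ is a truncation of $s$, so the chain $(\alpha,\fa)$ can be added. By Lemma \ref{lem:taylor}, $L_\gamma E_\alpha s\in K_\B$ for some $\gamma<\alpha$, and the induction hypothesis applies.
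\end{proof}

\begin{prop}\label{prop:tower}
There is a tower $(\B_\nu)_{\nu\in\on}$ with $\bigcup_\nu T_\nu=\no$.
\end{prop}
\begin{proof}
Enumerate $\no$ in order type $\on$, by non-decreasing length. Given a stage $\B$, let $s$ be the first number outside $T_\B$. It suffices to reach $s$ in set many steps, and we may assume that $s\notin K:=K_\B$. Then $s$ is the simplest element of its cut over $K$. Write $s=\ph+\eps y^\kappa$ with $\ph\in K$, $\eps,\kappa=\pm1$, $y$ new and $y^\kappa\prec\supp(\ph)$.

If $\fb$ is the simplest element of $D(y)$, then $\ph+\eps\fb^\kappa$ lies in the cut of $s$ and is $\sle s$ by Fact \ref{fact:simple}. Hence $\fb=y$, and the expansion of $y$ is a nest by Proposition \ref{prop:simplest}. Simple steps, which do not change $K$, provide $\ph$, $F_\Sigma$ and the required supports. One nested step then provides $y$.
\end{proof}

We fix such a tower, and call it \emph{the} tower. The next result plays the role of the well-nestedness theorem of \cite{BHb}.

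\begin{prop}\label{prop:recognition}
Consider any tower. Let $y$ be a follower of $\Sigma$ such that some $x_i$ lies in $T_\nu$. Then some nest added before stage $\nu$ has, after a shift, the scheme $\Sigma$ and is equivalent to $y$.
\end{prop}
\begin{proof}
Call $y_i$ \emph{$\mu$-old} if $L_\gamma y_i\asymp t$ for some $\gamma<\alpha_i$ and $t\in T_\mu\cap\PP$. In that case $t':=\ell_{\alpha_i}^{\uparrow\gamma}(t)\in T_\mu$ differs negligibly from $L_{\alpha_i}y_i$, so $\fd(x_{i+1})\in\supp(t')$. If $\alpha_i$ is a successor, then $t'\in\log T_\mu^{>0}$, so $\fd(x_{i+1})\in\B_\mu$. In all cases $y_{i+1}$ is $\mu$-old and $\fd(\log y_{i+1})\in\B_\mu$.

We may assume that $\nu$ is least such that some $y_i$ is $\nu$-old. Take a large $i$ with $\alpha_i\geq2$. Then $\fd(\log y_i)$ lies in $\B_\nu$ and in no earlier stage. So $\log y_i\asymp L_\beta\fa$ with $\beta<\alpha'$, where either $\nu=\mu+1$ and the chain $(\alpha',\fa)$ was added at the last step, or $\nu=0$, $\fa=\omega$ and $\alpha'=\infty$. Write $\alpha_i=1+\alpha^-$ and $\rho:=\beta+\alpha^-$. By Lemma \ref{lem:basic}(1,2), for some $n\in\Z$,
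\begin{equation}\label{eq:recog}
L_{\alpha_i}y_i=L_\rho\fa+n+\text{negligible}.
\end{equation}
The left side has two non-negligible monomials different from $1$, namely $\fd(\ph_i)$ and $\fd(x_{i+1})$. So $L_\rho\fa$ is not a monomial, whence $\rho\geq\alpha'$ and $\nu=\mu+1$. If $\rho>\alpha'$, then $L_\gamma y_i\asymp L_{\alpha'}\fa$ for some $\gamma<\alpha_i$, and $y_i$ is $\mu$-old. Therefore $\rho=\alpha'$.

Since $y_{i+1}$ is not $\mu$-old, $\fd(x_{i+1})$ is a monomial of $L_{\alpha'}\fa$ outside $T_\mu$. So the last step is nested. Let $\m$ be its nest, with scheme $(\alpha_j',\ph_j',\eps_j',h_j')$, and say $\fa=\m_j$. Then $x_{i+1}\sim x_{j+1}(\m)$ and $\eps_i=\eps_j'$. Also $h_i=h_j'$, because $\alpha_i$ and $\rho$ are both successors or both limits.

It follows that $L_\gamma y_{i+1}\asymp L_\gamma\m_{j+1}$ for $\gamma=\gamma_{i+1}$. So \eqref{eq:recog} holds at the index $i+1$ with $\fa=\m_{j+1}$, $\rho=\alpha_{i+1}$ and $n=0$. The same argument now shows that all four data of the two schemes agree there, and that $x_{i+2}\sim x_{j+2}(\m)$. We conclude by induction.
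\end{proof}

Thus every follower is equivalent to a unique nest, and every nest is a shift of a nest of the tower. For a nest $\m$, let $\fl_i$ be the last monomial of $\log z_i$. It equals $L_{\gamma_i+1}\m_i$ if $\gamma_i+1<\alpha_i$, and $x_{i+1}$ otherwise. Hence
\begin{equation}\label{eq:last}
\fl_i\succeq z_{i+1},\qquad\log x_i=\pm\fl_i\ \text{ or }\ \log x_i=\pm\ph_i\pm\fl_i.
\end{equation}

\begin{cor}\label{cor:gap}
In a nest, $\fb/x_{i+1}\succ z_{i+2}$ for all large $i$ and all $\fb\in\supp(\ph_i)$.
\end{cor}
\begin{proof}
Let the nest be added to $T_\mu$. Then $\log(\fb/x_{i+1})$ is positive and of the form $t\pm\fl_{i+1}$, with $t\in T_\mu$ and $\fl_{i+1}\notin T_\mu$. So it is $\succeq\fl_{i+1}\succeq z_{i+2}$.
\end{proof}

\section{Labels}

\subsection{The nests of a scheme}

Let $\Sigma$ be a scheme with a follower, and let $X(\Sigma)$ be the class of its nests. Let $C_j$ be the class of the first terms of the exact followers of the part of $\Sigma$ with indices $\geq j$. We call $\Sigma$ \textbf{constant} if its terms do not depend on $i$ for large $i$. The following lemma corresponds to \cite[Thm.~1.2]{BHb}.

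\begin{lem}\label{lem:cuts}
After discarding sufficiently many terms of $\Sigma$, the following hold.
\begin{enumerate}
\item Each $C_j$ is a cut over $F_\Sigma$, and $y_j\mapsto y_{j+1}$ is a monotone bijection $C_j\to C_{j+1}$.
\item $X(\Sigma)$, ordered by extending each nest backwards into $C_j$, is saturated.
\item If $\Sigma$ is not constant, then it is not a proper shift of itself, and there are $t_j\in F_\Sigma$ with $C_{j+1}<t_j<C_j$.
\end{enumerate}
\end{lem}
\begin{proof}
Consider the first nested step of the tower whose scheme is a shift of $\Sigma$. Let it add $\m$ to $\B$, and put $K:=K_\B$. We may assume that $\m$ has the scheme $\Sigma$, so that $F_\Sigma\subseteq K$ and $\m$ is an expansion over $K$. Proposition \ref{prop:recognition}, applied to the towers that continue from $\B$ by simple steps, shows that $K\cap C_j=\emptyset$.

The class $C_j$ is convex, because the maps $y_i\mapsto y_{i+1}$ are monotone and the conditions defining an exact follower are convex. It contains the cut of $\m_j$ over $F_\Sigma$. So it equals the cut of $\m_j$ over both $F_\Sigma$ and $K$, which proves (1).

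By Proposition \ref{prop:recognition}, $X(\Sigma)$ is the quotient of $C_j$ by equivalence. Each equivalence class is convex and has a countable cofinal and coinitial subset, obtained by pulling back the numbers $n^{\pm1}x_l$. Since $C_j$ is a cut over a set, (2) follows.

If $C_j=C_{j+1}$, then $\m_j$ and $\m_{j+1}$ have the same cut over $K$, so $\Sigma$ is constant. If $\Sigma$ has period $p$, then $C_j=C_{j+p}$ for large $j$, and $C_j=C_{j+1}$ by convexity. This gives (3).
\end{proof}

\begin{defn}
A nest $\n$ with scheme $(\alpha_i,\tilde\ph_i,\eps_i,h_i)$ \textbf{fits} the scheme $(\alpha_i,\ph_i,\eps_i,h_i)$ if there is $k$ such that $\ph_i-\tilde\ph_i\prec1/z_k(\n)$ for all large $i$. Two sequences in $\PP$ have the \textbf{same scale} if they are mutually coinitial.
\end{defn}

If two nests of the same scale fit the same scheme, then their own schemes are equal. Indeed, for fixed $k$ and large $i$ both numbers $\tilde\ph_i$ have support $\succ1/z_k$. By Lemma \ref{lem:cuts}(3), all followers of a non-constant scheme have the scale of $(t_j)$. This fails for constant schemes.

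\subsection{Constant schemes}

Let $\m$ be a nest of the constant scheme $(\alpha,\ph,\eps,h)$. By \eqref{eq:decay} we have $\ph\prec z_i$, so $h(y)=1/y$. Since $\m_i$ decreases, $\eps=-1$. For $\gamma<\alpha$ we have $\m_{i+1}<L_\gamma\m_i\leq\m_i$, so $L_\alpha L_\gamma\m_i-L_\alpha\m_i\prec1$. By Lemma \ref{lem:basic}(2) and Fact \ref{fact:hyp}(4), $\alpha=\omega^\eta$ with $\eta$ a limit. Consequently $L_\gamma s\equiv_\alpha s$ for all $s\in\PP$ and $\gamma<\alpha$.

Fix such an $\alpha$. For any $\ph\in\PP$, let $X(\ph)$ be the class of nests of the constant scheme $(\alpha,\ph,-1,1/y)$, and let $Y(\ph)$ be the class of nests that fit this scheme. Each element of $Y(\ph)$ lies in $X(\tilde\ph)$ for a truncation $\tilde\ph$ of $\ph$. Put
\[
U(\ph):=\{t\in\PP:t<L_\gamma E_\alpha\ph\text{ for all }\gamma<\alpha\},\qquad H(t):=1/(\ph-L_\alpha t).
\]
A number $t\in\PP$ lies in $U(\ph)$ exactly when it lies below the $\equiv_\alpha$-class of $E_\alpha\ph$, and exactly when $1/t$ is not negligible at $E_\alpha\ph$. By Lemma \ref{lem:basic}(1), for $t\in U(\ph)$ we have $H(t)\prec L_\gamma t$ for all $\gamma<\alpha$, and $H^{-1}(t)=E_\alpha(\ph-1/t)\in U(\ph)$. The map $H$ is increasing on $U(\ph)$.

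Let $C(\ph)$ be the class of $t\in U(\ph)$ with $H^n(t)\in\PP$ for all $n$. It is a final segment of $U(\ph)$. If $\m\in Y(\ph)$ and $i$ is large, then $H(t)\sim\m_{i+1}$ for all positive $t\asymp\m_i$. So $\m_i\in C(\ph)$, and $Y(\ph)$ is totally ordered by comparing terms of large index.

\begin{lem}\label{lem:constant}
\begin{enumerate}
\item If $t\in C(\ph)$, there is $\m\in Y(\ph)$ with $H^n(t)\sim\m_n$ for large $n$. If $\ph,t\in T_\nu$, then $\m$ lies in $T_\nu$.
\item If no term of $\ph$ is negligible at $E_\alpha\ph$, then $X(\ph)\neq\emptyset$.
\end{enumerate}
\end{lem}
\begin{proof}
(1) Remove from $\ph$ the terms that are $\prec1/H^k(t)$ for some $k$. If there are any, there is a largest one, so a single $k$ works for all of them. Then $(H^n(t))_{n>k}$ follows the truncated scheme, and Proposition \ref{prop:recognition} applies.

(2) The set consisting of $\ph$ and of the numbers $1/\fb$ with $1\succ\fb\in\supp(\ph)$ lies in $U(\ph)$. Choose $t\in U(\ph)$ above its images under all $H^{-n}$. Then $(H^n(t))_n$ is a follower, so there is a nest.
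\end{proof}

\subsection{Choosing the labels}

Let $\Lambda:=\no\times\Z\times\no^{\geq0}$, ordered lexicographically.

\begin{prop}\label{prop:labels}
One can attach \textbf{labels} $\lab_i(\m)$, for large $i$, to all nests $\m$, compatibly with shifts and so that the following hold.
\begin{enumerate}
\item If $\Sigma$ is non-constant and has a follower, $\lab_i$ is a bijection $X(\Sigma)\to\no$. Moreover $\lab_{i+1}=\pm\lab_i$ according as $\eps_ih_i$ is increasing or decreasing.
\item For $\alpha$ as above and every $\ph\in\PP$, $\lab_i$ is a bijection $Y(\ph)\to\Lambda$. Moreover $\lab_{i+1}=\lab_i-(0,1,0)$.
\item For $\m,\m'$ in one of these classes and large $i$, $\lab_i(\m)<\lab_i(\m')$ if and only if $\m_i<\m_i'$.
\end{enumerate}
\end{prop}
\begin{proof}
For (1), choose one scheme in each shift class, an index $j$, and an isomorphism $\lab_j:X(\Sigma)\to\no$, using Lemma \ref{lem:cuts}(2). The other labels are then determined, without ambiguity by Lemma \ref{lem:cuts}(3).

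For (2), it suffices to define isomorphisms $\lab_0:Y(\ph)\to\Lambda$ that agree on overlaps and turn the shift into translation of the middle coordinate. Call the convex hull of an orbit under shifts a \emph{block}. If $X(\ph)\neq\emptyset$, it is saturated. So its blocks form a saturated class, and the half-open interval between a nest and its next larger shift is isomorphic to $\no^{\geq0}$. Hence $X(\ph)$ is equivariantly isomorphic to $Z\times\Z\times\no^{\geq0}$ for any saturated class $Z$.

We proceed by recursion on the order type of $\supp(\ph)$. For $1\succ\fb\in\supp(\ph)$, let $\ph_\fb$ be the truncation of $\ph$ just before $\fb$. If some $\fb$ is negligible at $E_\alpha\ph$, then $Y(\ph)=Y(\ph_\fb)$ and there is nothing to do. Otherwise $X(\ph)\neq\emptyset$, and its complement in $Y(\ph)$ is the union of the classes
\[
Y_\fb:=\{\m\in Y(\ph):\m_k\prec1/\fb\text{ for some }k\}=\{\m\in Y(\ph_\fb):\m_k\prec1/\fb\text{ for some }k\}.
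\]
Each $Y_\fb$ is a shift-invariant initial segment of both $Y(\ph)$ and $Y(\ph_\fb)$. By Lemma \ref{lem:basic}(1), $1/\fb\in U(\ph_\fb)$. If $Y_\fb\neq\emptyset$, then $1/\fb\in C(\ph_\fb)$, and the nest attached to $1/\fb$ by Lemma \ref{lem:constant}(1) lies in the last block of $Y_\fb$.

So the labels already defined map $\bigcup_\fb Y_\fb$ isomorphically onto $Z_0\times\Z\times\no^{\geq0}$, where $Z_0$ is an initial segment of $\no$ with a cofinal subset, possibly empty. Then $Z:=\no\setminus Z_0$ is saturated, and we label $X(\ph)$ by $Z\times\Z\times\no^{\geq0}$. The recursion only has to record a cofinal subset of $Z_0$, so it is a recursion on sets.
\end{proof}

Let $\Sigma$ have a follower, and let $\sigma$ be a substitution defined on $F_\Sigma$. We write $\sigma\Sigma:=(\alpha_i,\sigma\ph_i,\eps_i,h_i)$. Let $Y_\sigma(\Sigma)$ be the class of nests that fit $\sigma\Sigma$ and, if $\Sigma$ is non-constant, have the scale of $(\sigma t_j)$. If $\Sigma$ is constant, this class is $Y(\sigma\ph)$. Otherwise all its elements have the same scheme. In both cases, \emph{an element of $Y_\sigma(\Sigma)$ is determined by its labels}. For the identity we get the class $Y(\Sigma)$, equal to $Y(\ph)$ or $X(\Sigma)$ respectively.

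\section{Substitutions}

\subsection{Summability}

Fix $g\in\PP$. Let $\W$ be the monoid generated by the infinitesimal monomials of all the numbers $L_{\gamma+1}g$. Every sum $\sum_{\gamma<\rho}L_{\gamma+1}g$ exists by Fact \ref{fact:hyp}(1), so $\W$ is well-based. The following condition is in the spirit of the near-supports of \cite{Bag22}.

\begin{defn}
A positive number $s\not\asymp1$ is \textbf{tame} if each monomial of $s/\fd(s)$ has the form $\w\fs$ with $\w\in\W$ and $1\preceq\fs\ll s$.
\end{defn}

The numbers $L_\gamma g=\exp L_{\gamma+1}g$ are tame, and the inverse of a tame number is tame. Each monomial of a tame $s\in\PP$ has the form $\w\z$ with $\w\in\W$ and $1\preceq\z\preceq s^2$.

\begin{prop}\label{prop:sum}
Let $\B$ be a stage of the tower, and let $\sigma:\B\to\PP$ satisfy:
\begin{enumerate}
\item[(S1)] if $\fb\prec\fc$, then $\sigma\fb\prec\sigma\fc$;
\item[(S2)] each $\sigma\fb$ is tame;
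\item[(S3)] if $\log\fb=\sum r_\fc\fc$, then $\sum r_\fc\sigma\fc$ exists and equals $\log\sigma\fb$.
\end{enumerate}
Then $\sigma$ extends uniquely to a strongly linear embedding of ordered fields $T_\B\to\no$ commuting with $\log$. The image of each monomial other than $1$ is tame.
\end{prop}
\begin{proof}
Let $V$ be the space of all $u=\sum r_\fb\fb\in\R((\B))$ for which $\sigma u:=\sum r_\fb\sigma\fb$ exists. By (S1), $\sigma$ preserves $<$ and $\prec$ on $V$. We claim that, for $u_0>u_1>\cdots$ in $V$, the numbers $M_i:=\exp\sigma u_i$ form a summable family.

Let $\mathfrak E_i$ be the well-based set of the infinitesimal monomials of all $\sigma\fb$ with $\fb\in\supp(u_i)$. On the pairs $(i,\fe)$ with $\fe\in\mathfrak E_i$, define a quasi-order by
\[
(i,\fe)\leq(j,\fe')\iff i\leq j\text{ and }(\fe'/\fe)^n\preceq M_i/M_j\text{ for all }n.
\]
We show that every sequence $(i_n,\fe_n)$ contains an increasing pair. Say $\fe_n\in\supp(\sigma\fb_n)$ with $\fb_n\in\supp(u_{i_n})$. We may assume that $i_n$ is non-decreasing. If a single $\supp(u_i)$ contains infinitely many $\fb_n$, we are done because $\mathfrak E_i$ is well-based. Otherwise, we may assume that $\fb_n\notin\supp(u_{i_m})$ for $m<n$. Write $\fe_n=\w_n\z_n$ with $1\preceq\z_n\preceq(\sigma\fb_n)^2$, and choose $m<n$ with $\w_n\preceq\w_m$. Since $\fb_n$ occurs in $u_{i_m}-u_{i_n}$,
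\[
\fe_n/\fe_m\preceq(\sigma\fb_n)^2\preceq\log^2(M_{i_m}/M_{i_n}),
\]
so $(i_m,\fe_m)\leq(i_n,\fe_n)$.

Now choose monomials $\n_i\in\supp(M_i)$ for infinitely many $i$. Each $\n_i$ is $\fd(M_i)$ times the product of a word in $\mathfrak E_i$. By Higman's lemma, the $i$-th word embeds in the $j$-th for some $i<j$. The unmatched letters are infinitesimal, so $\n_j/\n_i\preceq(M_j/M_i)^{1/2}\prec1$. Thus $(\n_i)$ cannot be non-decreasing, which proves the claim.

By (S3), the claim applies to the logarithms of any decreasing sequence in $\B$. Hence $V=\R((\B))$. Applying the claim again, the increasing homomorphism $e^u\mapsto\exp\sigma u$ extends by strong linearity to $T_\B$. The extension is clearly a field embedding commuting with $\log$. Finally, for $u\neq0$ each monomial of $e^{\sigma u}/\fd(e^{\sigma u})$ is a product of factors $\w\z$ with $1\preceq\z\preceq(\sigma u)^2$, so $e^{\sigma u}$ is tame.
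\end{proof}

\begin{lem}\label{lem:tame}
Let $\alpha\geq1$ and $u\in\PP$. Suppose that each infinitesimal monomial of $u$ has the form $\w\z$ with $\w\in\W$, where
\begin{itemize}
\item $1\preceq\z\preceq u^n$ for some $n$, if $\alpha$ is a successor;
\item $\z^{\pm1}\prec L_\beta E_\alpha u$ for all $\beta<\alpha$, if $\alpha$ is a limit.
\end{itemize}
Then $L_\beta E_\alpha u$ is tame for all $\beta<\alpha$.
\end{lem}
\begin{proof}
A tame $u$ satisfies the hypothesis for every $\alpha$. By induction on $\alpha$, it therefore suffices to prove the conclusion for a cofinal set of $\beta<\alpha$. If $\alpha=\beta+1$, then $L_\beta E_\alpha u=e^u$, which is clearly tame.

Otherwise, by Fact \ref{fact:hyp}(4), we may replace $\alpha$ by the last power of $\omega$ in its Cantor normal form. Let $\fa\equiv_\alpha E_\alpha u$ be atomic. Then $\delta:=u-L_\alpha\fa$ is the sum of the negligible terms of $u$, and Lemma \ref{lem:taylor} applies for all large $\gamma<\alpha$. Each monomial of $L_\gamma E_\alpha u/L_\gamma\fa$ is a product of factors $\w\z\q'$ with $\q'\in\Q$, and $1\preceq\z\q'\ll L_\gamma\fa$.
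\end{proof}

\subsection{Perturbing a nest}

Let $\n$ be a nest and put $v_i:=L_{\alpha_i}\n_i$. Let $\Q_i$ and $\q_i$ be given by Lemma \ref{lem:taylor} for $(\n_i,\alpha_i,\gamma_i)$. By \eqref{eq:decay},
\begin{equation}\label{eq:q}
1\preceq\q'\preceq\fl_i^2\preceq\log^2z_i\quad\text{and}\quad\q'x_{i+1}\succeq1\qquad(\q'\in\Q_i).
\end{equation}
Define monomials $\p_i$, up to a common factor, by $\p_{i+1}=\p_ix_{i+1}\q_{i+1}$. A sequence $(d_i)$ is \textbf{admissible} for $\n$ if $(\p_id_i)_i$ is summable and there is $k$ with $d_i\prec1/z_k$ for all large $i$. In that case $E_{\alpha_i}(v_i+d_i)\sim\n_i$ for large $i$, by Lemma \ref{lem:taylor}.

If the numbers $\ph_i$ in the scheme of $\n$ are changed by $\theta_i$, the corresponding changes $d_i$ of $v_i$ must satisfy
\begin{equation}\label{eq:system}
d_i=\theta_i+\eps_i\bigl(h_i(E_{\alpha_{i+1}}(v_{i+1}+d_{i+1}))-x_{i+1}\bigr).
\end{equation}
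As with the tree expansions of \cite{Sch}, we define \textbf{$i$-monomials} inductively. They are the monomials of $\theta_i$, and the products of $x_{i+1}$ with $k\geq1$ elements of $\Q_{i+1}$ and $k$ $(i+1)$-monomials.

\begin{lem}\label{lem:perturb}
\begin{enumerate}
\item Suppose that $(\p_i\theta_i)$ is summable and $\theta_i\prec1/z_{i_0}$ for all $i\geq i_0$. Then \eqref{eq:system} has an admissible solution $(d_i)_{i\geq i_0}$, with each $d_i$ supported on $i$-monomials. It is computed from $\theta$ by products and sums of summable families, by a procedure that depends only on $\n$.
\item Let $d,d'$ be admissible solutions for $\theta,\theta'$. For each large $i$ there is $j\geq i$ with $\p_i(d_i-d_i')\preceq\p_j(\theta_j-\theta_j')$. In particular, admissible solutions are unique.
\end{enumerate}
\end{lem}
\begin{proof}
(1) Normalize $\p_{i_0}=\q_{i_0}$, so that $\p_i\ll z_{i_0}$ for all $i\geq i_0$, and put $\xi_i=\p_id_i$. By Lemma \ref{lem:taylor}, the system becomes
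\[
\xi_i=\p_i\theta_i\pm\xi_{i+1}+\sum_{k\geq2}C_{i,k}\xi_{i+1}^k,\qquad\supp(C_{i,k})\subseteq(\Q_{i+1}/\p_{i+1})^{k-1}.
\]
By \eqref{eq:q}, $\max(\Q_{i+1}/\p_{i+1})=1/(\p_ix_{i+1})\preceq\Q_i/\p_i$. So $\mathfrak C:=\bigcup_i\Q_i/\p_i$ is well-based and $\preceq1$, and the expansion is valid for infinitesimal $\xi_i$. The set $\mathfrak E:=\bigcup_i\supp(\p_i\theta_i)$ is well-based and $\prec z_{i_0}^{-1/2}$.

Let $\mathfrak S$ be the semigroup of the products of at least one element of $\mathfrak E$ and any number of elements of $\mathfrak C$. By Neumann's lemma it is well-based, and each of its elements has a \emph{degree}, the maximal length of a factorization in $\mathfrak S$. For a summable sequence $\xi$ supported on $\mathfrak S$, put
\[
\Psi(\xi)_i:=\sum_{j\geq i}\pm\Bigl(\p_j\theta_j+\sum_{k\geq2}C_{j,k}\xi_{j+1}^k\Bigr),
\]
with the signs obtained by iterating the linear part of the system. A monomial has finitely many factorizations, and each factor occurs in finitely many $\xi_j$. So the double family is summable, and its tails $\Psi(\xi)_i$ again form a summable sequence supported on $\mathfrak S$.

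The coefficients of $\Psi(\xi)$ in degree $n$ depend only on those of $\xi$ in degrees $<n$. Hence $\sum_n(\Psi^{n+1}(0)-\Psi^n(0))$ exists, is a summable sequence, and is a fixed point of $\Psi$. It gives the required solution, with $d_i\prec z_{i_0}^{-1/3}\prec1/z_{i_0+1}$.

(2) Put $e_j=\p_j(d_j-d_j')$. For large $j$, Lemma \ref{lem:taylor} gives $e_j=\p_j(\theta_j-\theta_j')\pm e_{j+1}(1+o(1))$. If $e_i\succ\p_j(\theta_j-\theta_j')$ for all $j\geq i$, then $e_j\asymp e_i\neq0$ for all $j\geq i$. This contradicts summability.
\end{proof}

\subsection{Regular substitutions}

\begin{defn}
A substitution $\sigma$ on $T_\nu$, or on $\no$, is \textbf{regular} if for every nest $\m$ in its domain there is a nest $\n$, with the same $\alpha_i,\eps_i,h_i$ and the same labels, such that $(\sigma L_{\alpha_i}\m_i-L_{\alpha_i}\n_i)_i$ is admissible for $\n$.
\end{defn}

Then $\sigma\m_i\sim\n_i$ for large $i$, so $\n$ is unique. We denote it by $\sigma_*\m$. If $\Sigma$ is the scheme of $\m$, then $\sigma_*\m$ fits $\sigma\Sigma$ by \eqref{eq:system} and Lemma \ref{lem:taylor}. It follows that $\sigma_*$ maps the elements of $Y(\Sigma)$ in its domain into $Y_\sigma(\Sigma)$.

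Let $\Sigma$ have a follower. Let $A_i$ be the convex class of the numbers $x\in h_i(\PP)$ that are not negligible at $E_{\alpha_i}\ph_i$ and, if $\Sigma$ is non-constant, satisfy $x\prec\supp(\ph_i)$. Define $A_i^\sigma$ in the same way from $\sigma\ph_i$ and $\sigma(\supp(\ph_i))$. A number $t$ lies below, in, or above $A_i$ exactly when $\sigma t$ lies below, in, or above $A_i^\sigma$.

\begin{lem}\label{lem:target}
Let $\Sigma$ be as in Lemma \ref{lem:cuts}. Let $\sigma$ be a substitution defined on $F_\Sigma$ which sends monomials other than $1$ to tame numbers.
\begin{enumerate}
\item The same labels occur in $Y_\sigma(\Sigma)$ as in $Y(\Sigma)$.
\item If $\n\in Y_\sigma(\Sigma)$, then $x_{i+1}(\n)\in A_i^\sigma$ for large $i$.
\item Suppose that $L_{\alpha_i}y_i=\sigma\ph_i+\eps_ih_i(y_{i+1})$ for all $i$, and that the cut of $y_i$ over $\sigma F_\Sigma$ corresponds to $C_i$. Then $y_i\equiv_{\alpha_i}\n_i$ for some $\n\in Y_\sigma(\Sigma)$ and all large $i$.
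\end{enumerate}
\end{lem}
\begin{proof}
For constant $\Sigma$, use Proposition \ref{prop:labels}(2), the inclusion $C(\sigma\ph)\subseteq U(\sigma\ph)$, and Lemma \ref{lem:constant}(1). So let $\Sigma$ be non-constant.

A sequence $y$ as in (3) exists by saturation, because the maps $C_i\to C_{i+1}$ are given by functions which, like their inverses, preserve $F_\Sigma$. Take any such $y$, and form $x_i,z_i$ from it. It has the scale of $(\sigma t_j)$. Call $\z>0$ \emph{flat} if $\z^{\pm1}\prec z_l$ for all $l$. Since $\W$ is well-based, there is $k$ such that all its non-flat elements are $\prec1/z_k$.

Let $i$ be large and $\fb\in\supp(\ph_i)$. By Corollary \ref{cor:gap}, a nest of $\Sigma$ satisfies $x_{i+1}\prec\fb/t_l$ for some $l$. This is an inequality over $F_\Sigma$, so $\sigma\fb/x_{i+1}(y)$ exceeds all flat numbers. Consider a monomial $\fd(\sigma\fb)\w\fs$ of $\sigma\fb$. If $\w$ is not flat, the monomial is $\prec1/z_{k+1}$ by \eqref{eq:decay}. If $\w$ is flat, the monomial is $\sigma\fb$ times a flat number, so it is $\succ x_{i+1}$. Therefore
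\[
\sigma\ph_i=\tilde\ph_i+\theta_i,\qquad\supp(\tilde\ph_i)\succ x_{i+1},\qquad\theta_i\prec1/z_{k+1}.
\]
So $y$ follows the scheme $\tilde\Sigma$ with the terms $\tilde\ph_i$. This scheme is not constant. Otherwise $\sigma(\ph_i-\ph_{i+1})\prec1/z_{k+1}$ for large $i$, which forces $\ph_i=\ph_{i+1}$. Hence $Y_\sigma(\Sigma)=X(\tilde\Sigma)$, and (1) and (3) follow from Propositions \ref{prop:labels} and \ref{prop:recognition}.

For (2), note that $L_{\alpha_i}\n_i-\sigma\ph_i\sim\eps_ix_{i+1}(\n)$. This gives non-negligibility at $E_{\alpha_i}\sigma\ph_i$. Given $\fb\in\supp(\ph_i)$, let $\fc\in\supp(\ph_i)$ be largest such that $\sigma(\fc/\fb)$ is flat. By the above dichotomy, $\fd(\sigma\fc)$ occurs in the image of no other monomial of $\ph_i$. So it lies in $\supp(\tilde\ph_i)$. Corollary \ref{cor:gap} now gives $x_{i+1}(\n)\prec\sigma\fc/z_{i+2}(\n)\prec\sigma\fb$.
\end{proof}

\begin{thm}\label{thm:exist}
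For every $g\in\PP$ there is a regular substitution $\sigma_g$ on $\no$ with $\sigma_g\omega=g$. It sends monomials other than $1$ to tame numbers.
\end{thm}
\begin{proof}
We define $\sigma$ on $\B_\nu$ by recursion, so that (S1)--(S3) hold and the extension to $T_\nu$ is a regular substitution. Only the set of values on $\B_\nu\setminus\B_0$ has to be recorded. We start with $\sigma L_\gamma\omega:=L_\gamma g$. On each added chain we shall have $\sigma L_\beta\fa=L_\beta\sigma\fa$ for $\beta\leq\alpha$. This gives (S3), and makes the extension a substitution by Lemma \ref{lem:closed}. Conditions (S1)--(S3) pass to unions. By Proposition \ref{prop:recognition}, regularity has to be checked only for the nest added at a nested step. So consider one step over $T:=T_\nu$.

\smallskip
\emph{Simple step.} If $\alpha=1$, then $\fa\in T$ and there is nothing to do. Otherwise put $u:=L_\alpha\fa$ and $\sigma L_\beta\fa:=L_\beta E_\alpha\sigma u$. For $t\in T\cap\PP$, comparing $L_\beta\fa$ with $t$ amounts to comparing $u$ with $\ell_\alpha^{\uparrow\beta}(t)$. So all these comparisons, including equalities, are preserved, and (S1) holds. Each $\fb\in\supp(u)$ satisfies $\fb^{\pm1}\prec L_\beta\fa$ for all $\beta<\alpha$. These inequalities are preserved too, so Lemma \ref{lem:tame} gives (S2).

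\smallskip
\emph{Nested step.} Let $\m$ be the added nest and $\Sigma$ its scheme. By Lemma \ref{lem:target} there is $\n\in Y_\sigma(\Sigma)$ with the labels of $\m$. Below, $x_i,z_i,\fl_i,v_i,\p_i,\tilde\ph_i$ refer to $\n$, and $\theta_i:=\sigma\ph_i-\tilde\ph_i$. Choose $i_0$ such that $\theta_i\prec1/z_{i_0}$ and $x_i\in A_{i-1}^\sigma$ for all $i\geq i_0$.

\emph{(a) Order.} We claim that, for $t\in T$ and $j\geq i_0$, the number $\sigma t$ compares with every positive $x\asymp x_j$ as $t$ compares with $x_j(\m)$. Consider the monotone maps
\[
H_l(x):=\eps_l\bigl(L_{\alpha_l}h_{l-1}^{-1}(x)-\ph_l\bigr),
\]
and the maps $H_l^\sigma$ defined in the same way from $\sigma\ph_l$. The map $H_l$ preserves $T$, and $\sigma H_l=H_l^\sigma\sigma$; when $h_{l-1}=\log$, use $\ell_{\alpha_l}^{\uparrow1}$. Moreover, $H_l^\sigma$ sends positive numbers $\asymp x_l$ to numbers $\sim x_{l+1}$. Put $s_j:=t$, and $s_{l+1}:=H_l(s_l)$ as long as $s_l\in A_{l-1}$. By monotonicity, it suffices to prove the claim for one of the numbers $s_l$ and the index $l$.

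This is clear if some $s_l\notin A_{l-1}$. Otherwise, by Proposition \ref{prop:recognition} or Lemma \ref{lem:constant}(1), there is a nest $\m'\in Y(\Sigma)$ in $T$ with $s_l\sim x_l(\m')$ for large $l$. Then $\m'\neq\m$ and $\sigma s_l\sim x_l(\sigma_*\m')$. The nests $\sigma_*\m',\n\in Y_\sigma(\Sigma)$ have the labels of $\m',\m$. So the claim follows from Proposition \ref{prop:labels}(3).

As in the simple step, it follows that $L_\beta y$ compares with $\sigma t$ as $L_\beta\m_i$ compares with $t$, whenever $\beta<\alpha_i$ and $L_{\alpha_i}y-\sigma\ph_i\sim\eps_ix_{i+1}$. In particular, no $\fl_i$ is $\asymp$ to an element of $\sigma T$. As in Corollary \ref{cor:gap}, \eqref{eq:last} then gives
\begin{equation}\label{eq:gap}
\log(\sigma\fb/x_{i+1})\succeq\fl_{i+1}\qquad(\fb\in\supp(\ph_i),\ i\geq i_0).
\end{equation}

\emph{(b) The family $(\p_i\theta_i)$ is summable.} The number $\theta_i$ is a tail of $\sigma\ph_i$. So any monomial $\fe_i$ of $\p_i\theta_i$ has the form $\p_i\fd(\sigma\fb_i)\w_i\fs_i$, with $\fb_i\in\supp(\ph_i)$ and $\w_i,\fs_i$ given by tameness. Given such monomials for infinitely many $i$, choose $j\geq i+2$ with $\w_j\preceq\w_i$. Then
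\[
\frac{\fe_j}{\fe_i}\preceq\frac{x_{i+1}}{\sigma\fb_i}\cdot\q_{i+1}\cdot\prod_{l=i+2}^{j}x_l\q_l\cdot(\sigma\fb_j)\fs_j.
\]
By \eqref{eq:decay}, \eqref{eq:last} and \eqref{eq:q}, all factors after the first are bounded by powers of $\fl_{i+1}$. So $\fe_j\prec\fe_i$ by \eqref{eq:gap}, as required.

\emph{(c) Definition.} Let $d$ be given by Lemma \ref{lem:perturb}, and put $y_i:=E_{\alpha_i}(v_i+d_i)$ for $i\geq i_0$. Then
\[
L_{\alpha_i}y_i=\sigma\ph_i+\eps_ih_i(y_{i+1}).
\]
We use this equation to define the finitely many $y_i$ with $i<i_0$, and we set $\sigma L_\beta\m_i:=L_\beta y_i$. By (a) and descending induction, all comparisons between the new monomials and $T$ are preserved. In particular, $h_i(y_{i+1})$ is $\prec\sigma\ph_i$ and is not negligible at $E_{\alpha_i}\sigma\ph_i$. As in \eqref{eq:decay}, $y_{i+1}\prec L_\beta y_i$ for all $\beta<\alpha_i$. This proves (S1). Regularity holds by construction.

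\emph{(d) Tameness.} Let $b_i:=\max(\sigma\ph_i,z_{i+1})$, so that $b_i\preceq\log z_i$. We claim that every $i$-monomial has the form
\begin{equation}\label{eq:shape}
\w\z,\qquad\w\in\W,\quad x_{i+1}\preceq\z\preceq b_i^n\text{ for some }n.
\end{equation}
The monomials of $\sigma\ph_i$ have this form, by tameness and (a). For a product $x_{i+1}\prod\q'\w'\z'$, induction and \eqref{eq:q} give $1\preceq\q'\z'\preceq(\log z_{i+1})^n$. So \eqref{eq:shape} holds with $\z\preceq z_{i+1}^2$. The monomials of $v_i$ have the form \eqref{eq:shape} with $\w=1$. Hence Lemma \ref{lem:tame} applies to $v_i+d_i$, and (S2) holds for $i\geq i_0$. For $i<i_0$ the same lemma applies by descending induction, since $h_i(y_{i+1})$ is tame.
\end{proof}

\section{Composition}

\subsection{Monotonicity}

\begin{prop}\label{prop:lip}
Let $\sigma,\tau$ be regular substitutions on $\no$, and put $\Delta:=\tau-\sigma$. Let $I$ consist of $0$ and of the numbers that are $\prec\Delta L_\rho\omega$ for all $\rho$. Then $\Delta\delta\in I$ for every $\delta\prec1$.
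\end{prop}
\begin{proof}
The class $I$ is a convex group, closed under sums of summable families. Call $s\in\PP$ \emph{controlled} if $\Delta(1/s)\in I$, that is, if $\Delta s\in(\sigma s)(\tau s)I$. We use two closure properties.
\begin{enumerate}
\item[(i)] If $L_\alpha s$ is controlled, then so is $L_\beta s$ for $\beta<\alpha$. This follows from Lemma \ref{lem:basic}(4).
\item[(ii)] If $s\in\PP$ and each monomial $\neq1$ of $s$ is controlled or has a controlled inverse, then $s$ is controlled. Indeed, $\Delta$ maps each term of $s$ into $(\sigma s)(\tau s)I$.
\end{enumerate}
Suppose that all elements of a stage $\B$ are controlled. By (ii) and (i), so are all infinite monomials of $T_\B$. Hence $\Delta\delta\in I$ for all infinitesimal $\delta\in T_\B$, and all of $T_\B\cap\PP$ is controlled. So it suffices to show by induction that the elements of $\B_\nu$ are controlled.

For $\rho>\gamma$ we have $\Delta(1/L_\gamma\omega)\preceq\Delta(1/L_\rho\omega)$, which is zero or $\prec\Delta L_\rho\omega$. By Lemma \ref{lem:basic}(4), $\Delta L_\rho\omega$ is non-increasing in $\rho$ for $\preceq$. This settles $\B_0$. Simple steps are covered by (i).

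Consider a nested step that adds $\m$, with scheme $\Sigma$, to $T$. By (i) and (ii), it suffices to show that $z_i(\m)$ is controlled for infinitely many $i$. This is clear if $1/\sigma z_i(\m)$ and $1/\tau z_i(\m)$ lie in $I$ for all $i$. So assume, by symmetry, that $1/\sigma z_k(\m)\notin I$ for all large $k$. Put $\n:=\sigma_*\m$, and let $z_i,\p_i,\q_i$ refer to $\n$. Fix a large $k$, so that $I\prec1/z_k$.

If $t\in T\cap\PP$ and $\sigma t\prec z_k$, then $\Delta(1/t)\prec1/\sigma t$. Hence $\sigma t\sim\tau t$ and $\Delta t\in(\sigma t)^2I$. For $t=\ph_i$ with $i\geq k$, this gives $\Delta\ph_i\prec1/z_{k+1}$, so $\n$ fits $\tau\Sigma$. If $\Sigma$ is non-constant, it also gives $\sigma t_j\sim\tau t_j$ for large $j$. Thus $\n\in Y_\tau(\Sigma)$, and $\n=\tau_*\m$ because the labels agree.

By Lemma \ref{lem:perturb}(2), for each large $i$ there is $j\geq i$ with
\[
\Delta L_{\alpha_i}\m_i\preceq(\p_j/\p_i)\Delta\ph_j\in(\p_j/\p_i)(\sigma\ph_j)^2I.
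\]
By Lemma \ref{lem:taylor}, $\Delta(1/z_i(\m))\preceq(\q_i/z_i)\,\Delta L_{\alpha_i}\m_i$. Since $\q_i(\p_j/\p_i)(\sigma\ph_j)^2\ll z_i$, this number lies in $I$.
\end{proof}

The passage from infinitesimals to arbitrary numbers is a transfinite form of the reduction by iterated logarithms used in \cite{Man}.

\begin{cor}\label{cor:mono}
For each $g\in\PP$, $\sigma_g$ is the only regular substitution on $\no$ sending $\omega$ to $g$. If $g_1<g_2$ and $f\in\PP$, then $\sigma_{g_1}f<\sigma_{g_2}f$. More precisely, if $L_\rho f-L_\rho\omega\prec1$, then
\begin{equation}\label{eq:mono}
L_\rho\sigma_{g_2}f-L_\rho\sigma_{g_1}f\sim L_\rho g_2-L_\rho g_1.
\end{equation}
\end{cor}
\begin{proof}
If $\sigma\omega=\tau\omega$, then $I=\{0\}$. So $\sigma$ and $\tau$ agree on infinitesimals, hence everywhere. For \eqref{eq:mono}, apply the proposition to $\delta=L_\rho f-L_\rho\omega$. A suitable $\rho$ exists by Lemma \ref{lem:basic}(3), and $L_\rho$ is increasing.
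\end{proof}

\subsection{Associativity and inverses}

\begin{prop}\label{prop:assoc}
If $\sigma$ and $\tau$ are regular substitutions on $\no$, so is $\tau\sigma$.
\end{prop}
\begin{proof}
Let $\m$ be a nest, $\n:=\sigma_*\m$ and $\n':=\tau_*\n$. Let $d,d'$ be the corresponding admissible sequences. Primes refer to $\n'$, and unprimed symbols to $\n$. We must show that $d_i'+\tau d_i$ is admissible for $\n'$. The required bound follows from $\tau z_k\sim z_k'$. It remains to prove the summability of
\[
\p_i'\,\tau d_i=(\p_i'/\tau\p_i)\,\tau(\p_id_i).
\]
The family $(\tau(\p_id_i))$ is summable. So it suffices to show that the numbers $\p_i'/\tau\p_i$ are supported on a common well-based set.

Normalize $\p_k=\p_k'=1$ for a large $k$, and put $w_l:=\log(x_l\q_l)$. The monomials of $w_l$ lie between $z_{l+1}$ and $\log z_l$. So $(w_l)$ is summable, and so are $(\tau w_l)$ and $(w_l')$. Since $\tau\n_l\sim\n_l'$, each $w_l'-\tau w_l$ is infinitesimal. Now $\p_i'/\tau\p_i=\exp\sum_{k<l\leq i}(w_l'-\tau w_l)$, and Neumann's lemma applies.
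\end{proof}

\begin{prop}\label{prop:onto}
Each $\sigma=\sigma_g$ is surjective.
\end{prop}
\begin{proof}
Let $J:=\sigma(\no)$. We first show that every number $s$ can be written as $\sigma\ph+r$, where $r\prec\sigma(\supp(\ph))$ and $r$ is either zero or not $\asymp$ to any element of $J$. As in the integration procedure of \cite[\S7]{BM18}, choose terms $u_\nu$ with $\sigma u_\nu\sim s-\sum_{\mu<\nu}\sigma u_\mu$ for as long as possible. They decrease strictly for $\prec$. For $\nu>0$, the monomial $\fd(\sigma u_\nu)$ lies in the set $\supp(s)\cup\supp(\sigma u_\mu)$ for some $\mu<\nu$. A regressive function on $\on\setminus\{0\}$ is constant on a proper class \cite[\S7]{BM18}. So the process stops, and we take $\ph=\sum u_\nu$.

If $J\neq\no$, some $y\in\PP$ is therefore new over $J$. The field $J$ is closed under all $L_\gamma$ and $E_\gamma$, and $L_\rho y\sim L_\rho g\in J$ for large $\rho$. So we can expand $y$ as in Subsection \ref{sub:expansion}, using the above decomposition in place of truncation. We obtain a scheme $\Sigma$ and a sequence $(y_i)$ with
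\[
L_{\alpha_i}y_i=\sigma\ph_i+\eps_ih_i(y_{i+1}).
\]
Here $h_i(y_{i+1})$ is non-negligible and $\prec\sigma(\supp(\ph_i))$, and $L_\beta y_i$ is new over $J$ for all $\beta<\alpha_i$.

Any number in the cut over $F_\Sigma$ that corresponds to the cut of $y$ over $\sigma F_\Sigma$ starts an exact follower of $\Sigma$. So Lemma \ref{lem:target}(3) gives $\n\in Y_\sigma(\Sigma)$ with $y_i\equiv_{\alpha_i}\n_i$ for large $i$. By Lemma \ref{lem:target}(1), some $\m\in Y(\Sigma)$ has the labels of $\n$, and then $\n=\sigma_*\m$. Thus $y_i\equiv_{\alpha_i}\sigma\m_i\in J$, a contradiction.
\end{proof}

\begin{thm}\label{thm:comp}
The law $f\circ g:=\sigma_gf$ has the properties stated in Theorem A.
\end{thm}
\begin{proof}
Property (1) follows from Theorem \ref{thm:exist} and Proposition \ref{prop:onto}. The identity and $\sigma_{g_2}\sigma_{g_1}$ are regular, and they send $\omega$ to $\omega$ and $g_1\circ g_2$ respectively. So (2) follows from the uniqueness in Corollary \ref{cor:mono}, which also gives (3). By Proposition \ref{prop:onto}, each element of the monoid $(\PP,\circ)$ has a left inverse. So this monoid is a group.
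\end{proof}

\section{The derivation}

Consider functions of $\delta$ that are defined for all sufficiently small $\delta\in\no$. Call such a function \textbf{analytic} if it equals $\sum_kc_k\delta^k$ for all sufficiently small $\delta$, for some (necessarily unique) $c_k\in\no$; see \cite[\S3]{BM19}. If a group $\G$ of monomials contains the supports of all $c_k$, then $\sum c_k\delta^k$ exists for every $\delta\prec\G$, by Higman's lemma. Formal operations on power series are valid for such $\delta$. So analytic functions are closed under products. Those with $c_0\in\PP$ are closed under inversion, under $L_\gamma$ by Fact \ref{fact:hyp}(2), and under $E_\gamma$ by formal inversion of the Taylor series.

\begin{lem}\label{lem:ansum}
Let $\Phi_j(\delta)=\sum_kc_{j,k}\delta^k$ be a set of analytic functions such that $(\Phi_j(\delta))_j$ is summable for all small $\delta$. Then $\sum_j\Phi_j$ is analytic, with coefficients $\sum_jc_{j,k}$.
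\end{lem}
\begin{proof}
Let $\G$ be the group generated by all $\supp(c_{j,k})$, which is a set. Taking for $\delta$ a small monomial $\prec\G$ shows that each family $(c_{j,k})_j$ is summable. For every $\delta\prec\G$, the double family $(c_{j,k}\delta^k)$ is then summable and can be rearranged.
\end{proof}

\begin{prop}\label{prop:analytic}
For all $f\in\no$ and $g\in\PP$, the function $\delta\mapsto f\circ(g+\delta)$ is analytic.
\end{prop}
\begin{proof}
Fix $g$, and argue along the tower. By the closure properties above, the claim passes from $\B_\nu$ to $T_\nu$. It holds on $\B_0$ and is preserved by simple steps.

Consider a nested step adding $\m$, with scheme $\Sigma$, and let $\n:=(\sigma_g)_*\m$. Let $\tilde\ph_i$ and $i_0$ be as in the proof of Theorem \ref{thm:exist}. The claim holds on the set $F_\Sigma$. So for all small $\delta$ we have $\n\in Y_{\sigma_{g+\delta}}(\Sigma)$, whence $\n=(\sigma_{g+\delta})_*\m$. For the same reason, the analytic functions $\theta_i(\delta):=\ph_i\circ(g+\delta)-\tilde\ph_i$ are $\prec1/z_{i_0}(\n)$ for all $i\geq i_0$.

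The family $(\p_i\theta_i(\delta))$ is summable by part (b) of that proof, applied to $g+\delta$. So $\m_i\circ(g+\delta)=E_{\alpha_i}(v_i+d_i(\delta))$ for $i\geq i_0$, where $d(\delta)$ is the solution given by Lemma \ref{lem:perturb}. By that lemma and Lemma \ref{lem:ansum}, each $d_i(\delta)$ is analytic. The claim follows for the chains with $i\geq i_0$, and then for the remaining ones by descending induction.
\end{proof}

\begin{defn}
We let $\partial f$ be the coefficient of $\delta$ in $f\circ(\omega+\delta)$.
\end{defn}

\begin{thm}\label{thm:der}
The map $\partial$ is a surreal derivation with the properties stated in Theorem B.
\end{thm}
\begin{proof}
Clearly $\partial$ is an $\R$-linear derivation with $\partial\omega=1$. It commutes with infinite sums by Lemma \ref{lem:ansum}. Substitutions commute with $\exp$ and $L_\alpha$, so $\partial e^f=e^f\partial f$ and $\partial L_\alpha g=\partial g/\prod_{\beta<\alpha}L_\beta g$.

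For $f\in\PP$ and large $\rho$, \eqref{eq:mono} gives $\partial L_\rho f\sim\partial L_\rho\omega>0$. Hence $\partial f>0$. Every $f\notin\R$ has the form $\pm s$ or $r\pm1/s$, with $s\in\PP$ and $r\in\R$. It follows that $\ker\partial=\R$, and (3) follows from Theorem A(3).

Write $f\circ(\omega+\delta)=\sum c_k\delta^k$ and apply the automorphism $\sigma_g$. By associativity, $f\circ(g+\delta)=\sum(c_k\circ g)\delta^k$ for all small $\delta$. In particular, the derivative of the function $g\mapsto f\circ g$ is $g\mapsto\partial f\circ g$. Differentiating the power series repeatedly gives $k!\,c_k=\partial^kf$, which is (2). Finally,
\[
(f\circ g)\circ(\omega+\delta)=f\circ(g+\delta\,\partial g+\cdots)=f\circ g+(\partial f\circ g)\,\partial g\cdot\delta+\cdots,
\]
which is the chain rule.
\end{proof}

For Theorem C we use the method of \cite{ADH19}. An $H$-field with constant field $\R$ is \textbf{grounded} if its value group has a smallest non-trivial archimedean class.

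\begin{fact}[{\cite{ADH17}; see \cite[\S1]{ADH19}}]\label{fact:adh}
Let an $H$-field $K$ be a directed union of spherically complete grounded $H$-subfields $E$. Suppose that for each $E$, some element of $E\cap\partial K$ has the largest valuation attained by $\partial f/f$ for $0\neq f\in E$, $f\not\asymp1$. Then $\partial K=K$, and $K$ is $\omega$-free and newtonian. Moreover, every Liouville closed, $\omega$-free, newtonian $H$-field with small derivation is elementarily equivalent to the field of transseries.
\end{fact}

\begin{thm}\label{thm:closed}
$(\no,\partial)$ is a Liouville closed $H$-field with small derivation, elementarily equivalent to the field of transseries.
\end{thm}
\begin{proof}
Any surreal derivation makes $\no$ an $H$-field, and $\partial$ is small because $\partial\omega=1$. Every set of monomials is contained in a set-sized group $\G_0$ of monomials with $\supp(\partial\m)\subseteq\G_0$ for all $\m\in\G_0$. By Lemma \ref{lem:basic}(3), there is $\rho$ such that $L_{\rho+1}\omega\preceq\supp(\log\m)$ for all $\m\in\G_0$.

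Let $\G$ be generated by $\G_0$ and all products $\prod_{\beta\leq\rho}(L_\beta\omega)^{r_\beta}$. Then $E:=\R((\G))$ is spherically complete and closed under $\partial$. Every $\m\neq1$ in $\G$ satisfies $\log\m\succeq\log L_\rho\omega$. So $E$ is grounded, and the valuation in Fact \ref{fact:adh} is that of $\partial L_\rho\omega/L_\rho\omega=\partial L_{\rho+1}\omega$. These fields $E$ form a directed system with union $\no$. Hence $\partial$ is surjective. Since $\no$ is real closed and closed under $\exp$, it is Liouville closed, and Fact \ref{fact:adh} completes the proof.
\end{proof}

\end{document}
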